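# An odd-primary Real Brown–Peterson spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every odd prime $p$ we construct the $C_p$-equivariant ring spectrum $BP_{\mu_p}$ conjectured by Hill, Hopkins and Ravenel. Its underlying ring is $BP^{\wedge(p-1)}$ and its geometric fixed points are $H\mathbb F_p$. We also prove, at odd primes and all heights, their conjecture that finite subgroups of the Morava stabilizer group of order divisible by $p$ act linearly on $\pi_*E$. Finally we determine all differentials in the $C_p$-Tate spectral sequences of $BP_{\mu_p}$ and of Morava $E$-theory.

## 1. Introduction

At the prime 2, equivariant computations of higher real $K$-theories start from $BP_{\mathbb R}$ and its differentials [HK]. This holds for the solution of the Kervaire problem [HHR1], and for Wu's recent families of slice differentials at all heights [Wu].

For odd $p$, Hill, Hopkins and Ravenel [HHR2] conjectured an analogue: a $C_p$-ring spectrum with underlying spectrum $BP^{\wedge(p-1)}$ and geometric fixed points $H\mathbb F_p$. Hahn, Senger and Wilson [HSW] call its construction "one of the most intriguing problems in stable homotopy theory today". To my knowledge, the best previous results are as follows.

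- Hu, Kriz, Somberg and Zou [HKSZ] built a $C_p$-spectrum with some of the conjectured properties, using an equivariant Brown–Peterson tower. I know of no construction of the conjectured ring spectrum.
- Hopkins and Miller computed the $C_p$-action on Morava $E$-theory, and the differentials, at height $p-1$ (see [Na]). Hahn, Senger and Wilson constructed $\mu_p$-orientations at that height.
- Hill–Hopkins–Ravenel, and independently Ray, conjectured that finite subgroups act linearly at all heights. Belmont and Ray [BR, Conjecture 0.3] assume this to compute $H^*(C_9;\pi_*E_6)$.
- Hill, Hopkins and Ravenel have announced the $C_p$-computation at heights $k(p-1)$; see [Ra]. I know of no published proof for $k>1$.

Throughout, $p$ is odd, everything is $p$-local, $C=\langle\gamma\rangle$ has order $p$, and $q_j=2(p^j-1)$. Put $\mathrm{Tr}=\sum\gamma^i$, $Ny=\prod\gamma^iy$ and $\bar\rho=\mathbb Z_{(p)}[C]/(\mathrm{Tr})$. For a $C$-ring $U$, put
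$$U[\bar\rho y]=U[y,\gamma y,\dots,\gamma^{p-1}y]/(\mathrm{Tr}\,y).$$

The Tate spectral sequence of $X$ is that of the filtered spectrum $T_t(X)=(\tau_{\ge t}X)^{tC}$. A class in $\hat H^s(C;\pi_tX)$ has *weight* $t$ and *stem* $t-s$. The differential $d_r$ raises weight by $r-1$. Let $x\in \hat H^2(C;\mathbb Z)$ be the standard generator and let $b=x^{-1}$.

**Theorem A.** *Let $n=1$ if $p=3$, and $n=2$ if $p\ge5$. The $\mathbb E_n$-ring $BP^{\wedge(p-1)}$ admits a coherent $C$-action. The resulting ring $R$ has the following properties.*

1. *$\pi_*R=\mathbb Z_{(p)}[\bar\rho y_1,\bar\rho y_2,\dots]$, with $|y_j|=q_j$.*
2. *Its Tate spectral sequence has*
$$E_2=\mathbb F_p[b^{\pm1}]\otimes\Lambda(h_1,h_2,\dots)\otimes\mathbb F_p[f_1,f_2,\dots].$$
*Here $h_j$ has stem $2p^{j-1}-1$ and weight $q_j$, and $f_j$ has stem $q_j$ and weight $pq_j$. Both are permanent cycles. Up to units, all differentials are generated by*
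$$d_{2p^j-1}\big(b^{p^{j-1}}\big)=h_j,\qquad d_{2(p-1)(p^j-1)+1}\big(b^{(p-1)p^{j-1}}h_j\big)=f_j. \tag{1.1}$$
3. *$R^{tC}\simeq H\mathbb F_p$.*

*Hence $BP_{\mu_p}:=F(EC_+,R)$ is an $\mathbb E_n$-ring in genuine $C$-spectra, with underlying ring $BP^{\wedge(p-1)}$ and geometric fixed points $H\mathbb F_p$.*

**Theorem B.** *Let $E$ be the Morava $E$-theory of a formal group $\Gamma$ of height $\ell$ over a perfect field $\mathbb F$, and put $W=W(\mathbb F)$. Let $G\subset\mathrm{Aut}(\Gamma)$ be finite of order divisible by $p$. Then there are a $W[G]$-lattice $M$ of rank $\ell$, in degree $-2$, and an equivariant ring isomorphism*
$$\mathrm{Sym}_W(M)[\Delta^{-1}]^\wedge_I\cong\pi_*E.$$
*Here $\Delta$ is the product of the $G$-translates of an element of $M$, and $I$ is a maximal graded ideal. If $G=C_{p^a}$, then $M$ is a sum of copies of $W\otimes\mathrm{Ind}_C^G\bar\rho$.*

**Theorem C.** *Let $E$ have height $k(p-1)$ over $\overline{\mathbb F}_p$, and let $C\subset \mathrm{Aut}(\Gamma)$. The Tate spectral sequence of $E$ has*
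$$E_2=\overline{\mathbb F}_p[b^{\pm1},\delta^{\pm1}]\otimes\Lambda(h_1,\dots,h_k)\,[[f_1,\dots,f_{k-1}]].$$
*Here $\delta$ has stem $2$ and weight $2p$, and $f_k$ is a unit. The classes $\delta,h_j,f_j$ are permanent cycles. The differentials are generated by (1.1) for $j\le k$. The ring $\pi_*E^{hC}$ has a unit of degree $d$ if and only if $2p^{k+1}\mid d$.*

I do not claim that $R$ is unique, and I do not construct an equivariant map $R\to E$.

The idea of the construction is to let the height tend to infinity. In a growing range of degrees, suitable structured quotients of Morava $E$-theory differ from the desired ring only by cohomologically trivial modules. Such modules cause no equivariant obstructions.

### Conventions and cited results

"Equivariant" refers to $\mathrm{Fun}(BC,\mathrm{Sp})$. Completions of graded objects are taken degreewise. Write $\mathcal H(M)=\hat H^*(C;M)$, and call $M$ *acyclic* if $\mathcal H(M)=0$. If $M$ is acyclic and torsion-free, then $A\otimes M$ is acyclic for every $C$-module $A$ [Se, Ch. IX]. For a $C$-ring $U$, the norm $N:U\to\hat H^0(C;U)$ is a $C$-invariant ring homomorphism.

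Besides Lubin–Tate theory and the Goerss–Hopkins–Miller theorem [GH], we use the following.

- **Quotients** [Bu, Theorem 1.5]. Let $v:\mathcal I\to\mathbf 1$ be a map in a stably symmetric monoidal $\infty$-category. If $\mathbf 1/v$ has a unital multiplication, then $\mathbf 1/v^a$ is an $\mathbb E_n$-algebra for $a\ge n+1$.
- **Orientations.** $BP$ is an $\mathbb E_4$-retract of $MU_{(p)}$ [BM]. Every complex orientation of an even $\mathbb E_2$-ring lifts to an $\mathbb E_2$-map [CM, Theorem 1.2].
- **Postnikov theory** [Lu, §7.4.1; BM]. Postnikov extensions of connective $\mathbb E_n$-rings are functorially classified by André–Quillen cohomology.
- **Tate diagonal** [NS, §§I.3, III.1, IV.1]. The functor $(-)^{tC}$ is lax symmetric monoidal. There is a natural multiplicative map $X\to(X^{\wedge p})^{tC}$. For $H\mathbb F_p$ it induces the total Steenrod power.
- **Miller's splitting** [Mi]. The spectrum $\Sigma^\infty U$ is a sum of Thom spectra over the spaces $BU(i)$. Each summand has cells of only one parity.

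## 2. Linearization

A traceless element $y$ has a class $[y]\in\hat H^{-1}=\ker\mathrm{Tr}/\mathrm{im}(\gamma-1)$.

**Lemma 2.1.** $\mathcal H(U[\bar\rho y])=\mathcal H(U)\otimes\mathbb F_p[Ny]\otimes\Lambda([y])$.

*Proof.* The polynomial ring on $y,\dots,\gamma^{p-1}y$ is the sum of $U[Ny]$ and an induced module. The element $\mathrm{Tr}\,y$ is a non-zero-divisor that acts as zero on Tate cohomology. In the resulting long exact sequence, the boundary of $[y]$ is $1$. ∎

In particular $\hat H^{\rm odd}(C;\mathrm{Sym}^p\bar\rho)=0$. We also obtain the following.

**(2.1)** *Suppose $|y|\equiv|y'|\equiv-2 \pmod {2p}$. Then every invariant of degree $q_j$ in $\mathbb Z_{(p)}[\bar\rho y,\bar\rho y']$ is a trace.*

Indeed, the even Tate classes have weight $0$ or $-4$ modulo $2p$.

### The ring $R_*$

Let $F$ be a formal group with trivialized Lie algebra. The series $\exp_F(pX)$ is universally integral and divisible by $p$, because $p^i/i!\in p\mathbb Z_{(p)}$ for $i\geq 1$. It is a $p$-typical curve. A *balanced tuple* consists of $F$ and $p$-typical curves $\phi_0,\dots,\phi_{p-1}$, each with derivative $1$, such that
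$$\phi_0+_F\dots+_F\phi_{p-1}=\exp_F(pX).$$
The first $p-1$ curves are arbitrary and determine the last. So balanced tuples are represented by $R_*:=\pi_*BP^{\wedge(p-1)}$. Cyclic permutation of the curves gives a $C$-action on $R_*$.

Write $\log\phi_i=\sum_j(\gamma^im_j)X^{p^j}$ with $m_0=1$. Balance says that $\mathrm{Tr}\,m_j=0$ for $j\ge1$. Hence
$$K:=H_*(BP^{\wedge(p-1)};\mathbb Z_{(p)})=\mathbb Z_{(p)}[\bar\rho m_1,\bar\rho m_2,\dots].$$

Define $t_j$ by $\phi_1(X)=\sum^F_{j\ge0}\phi_0(t_jX^{p^j})$, and let $v_j$ be the usual generators for the coordinate $\phi_0$. Modulo decomposables, $v_j=pm_j$ and $t_j=(\gamma-1)m_j$. So the indecomposables of $R_*$ in degree $q_j$ form the module $(\gamma-1)\bar\rho m_j\cong\bar\rho$, generated by $t_j$.

Let $R^j\subset R_*$ be the subring generated in degrees $\le q_j$. Then, for some invariant $o_j\in R^{j-1}$,
$$R^j=R^{j-1}[t_j,\dots,\gamma^{p-1}t_j]/(\mathrm{Tr}\,t_j-o_j).\tag{2.2}$$

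**Lemma 2.2.** *Suppose that for $j\le k$ there are traceless elements $y_j\in t_j+R^{j-1}$ of degree $q_j$. Fix an equivariant graded retraction $R_*\to R^k$. Let $\omega:R^k\to\mathbb F_p$ send every $\gamma^iy_k$ to $1$ and the other generators to $0$. Then the formal group $\Gamma$ at $\omega$ has height $\ell=k(p-1)$. Moreover $dv_1,\dots,dv_\ell$ form a basis of the cotangent space of $R^k/p$ at $\omega$.*

*Proof.* Since $\omega$ is fixed, $g=\sum^\Gamma t_jX^{p^j}$ is an automorphism of $\Gamma$, and $\phi_i=g^i\phi_0$. Balance gives $\sum g^i=0$. So $p$ is a unit times $(g-1)^{p-1}$ in $\mathrm{End}\,\Gamma$. The series $g-1$ begins with $X^{p^k}$, so the height is $\ell$.

By Lubin–Tate theory, the common kernel of $dv_1,\dots,dv_\ell$ consists of the tangent vectors along which the formal group is strictly trivial. Here $dv_\ell$ detects rescaling of the Lie algebra. This kernel is $C$-stable, so if it is nonzero it contains a nonzero fixed vector.

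A fixed vector deforms the pair $(\Gamma,g)$ over $\mathbb F_p[\epsilon]$. If the deformation of $\Gamma$ is strictly trivial, rigidity of endomorphisms shows that $g-1$ still begins with exactly $X^{p^k}$. Thus $dt_1,\dots,dt_k$ vanish on the vector, and so do their translates. The vector is therefore zero. Since the tangent space has dimension $\ell$, the lemma follows. ∎

**Theorem 2.3.** *There are traceless $y_j\in t_j+R^{j-1}$ of degree $q_j$ for all $j$. Hence $R_*=\mathbb Z_{(p)}[\bar\rho y_1,\bar\rho y_2,\dots]$.*

*Proof.* Take $y_1=t_1$. Given $y_1,\dots,y_{j-1}$, we must show that $o_j$ is a trace in $R^{j-1}$.

*Step 1: a linear family of balanced tuples.* Put $S=R^1$. By (2.1) and (2.2), the identity of $S$ extends, one generator at a time, to an equivariant graded retraction $R_*\to S$. This gives a balanced tuple $(\phi_i)$ over $S$.

Let $|c_l|=q_l$. Over $S[\bar\rho c_l]$, consider the curves $\sum^F_{i\ge l}\phi_0(a_iX^{p^i})$, where $a_i$ has degree $q_i$ and lies in the ideal $(\bar\rho c_l)$. They form a complete filtered $C$-module. Its graded pieces are the degree $q_i$ parts of that ideal, which have $\hat H^0=0$ by (2.1). Successive approximation therefore gives a traceless curve $\psi_l$ with leading coefficient $c_l$.

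Put $T=S[\bar\rho c_1,\dots,\bar\rho c_{j-1}]$. The curves $\phi_i+_F\sum^F_{l<j}\gamma^i\psi_l$ form a balanced tuple. It is classified by an equivariant map $R_*\to T$.

*Step 2: tangent spaces.* Let $\omega$ be the fixed $\mathbb F_p$-point of $T$ with $t_1=1$ and all $c_l=0$. We claim that $\mathrm{Spec}\,T/p\to\mathrm{Spec}\,R^{j-1}/p$ is surjective on tangent spaces at $\omega$.

Extend a given tangent vector of $R^{j-1}$ to $R_*$. By Lemma 2.2 with $k=1$, we may subtract a vector coming from $S$ and assume that the formal group is constant. The vector then changes $\phi_i$ by $\epsilon\sum_la_{il}X^{p^l}$, where $\sum_ia_{il}=0$. The directions $c_1,\dots,c_{j-1}$ successively remove the terms with $l<j$. The remaining terms do not affect $R^{j-1}$. This proves the claim.

*Step 3: the obstruction vanishes.* The cotangent spaces of $R^{j-1}/p$ and $T/p$ are free of ranks $j-1$ and $j$ over the self-injective local ring $\bar\rho/p$. So the first has a free complement in the second, generated by $dy$ for a linear form $y$ in the variables of $T$. The resulting equivariant map
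$$U:=R^{j-1}[\bar\rho y]\to T$$
is an isomorphism on completed local rings at $\omega$.

The image of $o_j=\mathrm{Tr}\,t_j$ in $T$ is a trace. Completion at a fixed point is flat base change over $U^C$. So the class of $o_j$ in $\hat H^0(C;U)$ is killed by an invariant $s$ with $\omega(s)\ne0$. The class of $s$ is not nilpotent. By Lemma 2.1, $\mathcal H(U)$ is an exterior algebra over a domain, so $s$ is a non-zero-divisor. Thus $o_j=0$ in $\mathcal H(U)$, and hence in its subring $\mathcal H(R^{j-1})$. ∎

## 3. Lubin–Tate rings and Theorem B

Choose generators $y_j$ as in Theorem 2.3, and regard $R^k$ as the quotient of $R_*$ by all $\bar\rho y_j$ with $j>k$. Let $B_*=B\langle k\rangle_*$ be the completion of $R^k[(Ny_k)^{-1}]$ at the kernel of the map to $\mathbb F_p[y_k^{\pm1}]$ that sends $\gamma^iy_k$ to $y_k$ and the other generators to $0$. By Lemma 2.1 and flatness of completion,
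$$\mathcal H(B_*)=\mathbb F_p[b^{\pm1},(Ny_k)^{\pm1}]\otimes\Lambda([y_1],\dots,[y_k])\,[[Ny_1,\dots,Ny_{k-1}]].\tag{3.1}$$

By Lemma 2.2, the maximal graded ideal of $B_*$ is generated by the regular sequence $p,v_1,\dots,v_{\ell-1}$. Hence
$$E_*=W(\mathbb F_{p^k})\otimes_{\mathbb Z_p} B_*[u]/(u^{p^k-1}-y_k),\qquad |u|=2,$$
is the coefficient ring of a Morava $E$-theory of height $\ell=k(p-1)$. It is Galois over $B_*$ with group $G'=\mu_{p^k-1}\rtimes\mathrm{Gal}(\mathbb F_{p^k}/\mathbb F_p)$.

By Hensel's lemma, the $C$-action extends uniquely to $E_*$ so as to fix the graded residue field. It commutes with $G'$ and preserves the formal group. The Goerss–Hopkins–Miller theorem realizes the action of $C\times G'$ on $E$. Thus
$$B\langle k\rangle:=E^{hG'}$$
is an $\mathbb E_\infty$-ring with $C$-action and homotopy $B_*$. The curve $\phi_0$ gives a ring map $o:BP\to B\langle k\rangle$, and $\gamma^io$ corresponds to $\phi_i$.

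**Proof of Theorem B.** The Sylow $p$-subgroup $P$ of $G$ is normal and cyclic, since $G$ lies in the maximal order of a $p$-adic division algebra and $p$ is odd. Let $C\subset P$ have order $p$. Then $\ell=k(p-1)$ for some $k$. Put $V=E_{-2}/(p,\mathfrak m^2)$, which has dimension $\ell$.

We claim that the $C$-traceless elements of $E_{-2}$ surject onto $V$, and that $V$ is free over $\mathbb F[C]/(\mathrm{Tr})$.

In the model above, the traceless elements $y_j(Nu)^{-p^{j-1}}$, for $1\le j\le k$, map to a basis of $V$ over $\mathbb F[C]/(\mathrm{Tr})$. The claim is insensitive to extension of $\mathbb F$, by exactness of completed base change. Over an algebraically closed field, $\Gamma$ is unique and all its automorphisms of order $p$ are conjugate. This follows from Skolem–Noether, since the centralizer of such an automorphism contains elements of every valuation. The claim follows in general.

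Put $\Lambda=W[G]/(\mathrm{Tr})$, and let $g$ generate $P$, of order $p^a$. Modulo $p$ we may take $\gamma-1=(g-1)^{p^{a-1}}$. The claim forces every Jordan block of $g$ on $V$ to have size $p^{a-1}(p-1)$. So $V$ is free over $\mathbb F[P]/(\mathrm{Tr})$. Averaging over $G/P$ shows that $V$ is projective over $\Lambda/p$.

Lift $V$ to a projective $\Lambda$-module $M$, and lift $M\to V$ to the traceless elements of $E_{-2}$. Choose a $W$-basis $x_0,\dots,x_{\ell-1}$ of $M$ such that $x_0$ maps to a unit and the others map into $\mathfrak mE_{-2}$. Then the ratios $x_i/x_0$ are power series generators of $E_0$. This gives the isomorphism, with $\Delta=\prod_{g\in G}gx_0$. If $G=P$, then $M$ is free over $\Lambda=W\otimes\mathrm{Ind}_C^G\bar\rho$. ∎

## 4. Construction of $R$

Let $B$ be an $\mathbb E_\infty$-ring with $C$-action. Applying $\gamma^i$ to the $i$th factor and multiplying gives a map $\nu:B^{\wedge p}\to B$. It is equivariant for the cyclic permutation action on the source. So for $y\in\pi_tB$ with $t$ even, the class $Ny$ lifts to an equivariant map $(S^t)^{\wedge p}\to B$.

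**Proposition 4.1.** *There are connective even rings with $C$-action, namely an $\mathbb E_\infty$-ring $\mathbf B$ and an $\mathbb E_n$-$\mathbf B$-algebra $Q$, with these properties.*

1. *The translates of a ring map $o:BP\to\mathbf B$ induce an equivariant map $\theta:R_*\to\pi_*\mathbf B$.*
2. *$\pi_*\mathbf B\to\pi_*Q$ is surjective.*
3. *$R_*\to\pi_*Q$ is injective, with torsion-free acyclic cokernel.*

*Proof.* Fix $D\geq 0$. Let $a_i\ge p-1$ be minimal with $a_ipq_i>D$. Then $a_i=p-1$ for almost all $i$, and for those $i$ we have $p(a_i-1)+1=(p-1)^2$. Hence
$$\sum_{i=1}^{k-1}\big(p(a_i-1)+1\big)q_i\le(p-1)q_k-2k(p-1)^2+c(D),\tag{4.1}$$
where $c(D)$ is independent of $k$. Choose $k$ so large that $q_k>D$ and the right side is less than $(p-1)q_k$. Put $B=B\langle k\rangle$, and work in equivariant $B$-modules.

The map $B/Ny_i\to\mathrm{Sym}^2(B/Ny_i)$ is an equivalence. Indeed, its cofiber is, on underlying modules, the symmetric square of an odd suspension of $B$, and $2$ is invertible. So $B/Ny_i$ has a unital multiplication. Since $a_i\ge n+1$, Burklund's theorem makes
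$$Q_D=\bigotimes_{i<k}B/(Ny_i)^{a_i}$$
an equivariant $\mathbb E_n$-$B$-algebra.

The sequence $p,Ny_1,\dots,Ny_{k-1}$ is regular on $B_*$. So $\pi_*Q_D$ is a torsion-free quotient of $B_*$. The $Ny_i$ also form a regular sequence on (3.1). Hence $\mathcal H(\pi_*Q_D)$ is the quotient of (3.1) by the elements $(Ny_i)^{a_i}$.

Consider a nonzero monomial of this quotient. By (4.1), its factors of index $i<k$ have total weight in $[0,(p-1)q_k)$. Its factors of index $k$ have total weight $sq_k$ with $s\equiv0$ or $1\pmod p$. If the whole monomial has weight in $[0,D]$, then $s=0$. Therefore $R_d\to\pi_dQ_D$ is an isomorphism on $\mathcal H$ for $0\le d\le D$.

This map is also injective modulo $p$. To see this, map $\pi_*Q_D$ further to
$$\mathbb F_p[y_k^{\pm1}]\otimes R^{k-1}/(\text{degrees}>D).$$

Now fix a nonprincipal ultrafilter on the integers $D$. Let $\mathbf B$ and $Q$ be the connective covers of the ultraproducts of the rings $B\langle k(D)\rangle$ and $Q_D$. (Compare [BSS], where the prime varies instead of the height.) Homotopy groups, Tate cohomology and reduction modulo $p$ commute with ultraproducts. Each $\hat H^s(C;R_d)$ is finite, so it equals its ultrapower. All three properties follow. ∎

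Let $\mathsf R$ denote the nonequivariant $\mathbb E_n$-ring $BP^{\wedge(p-1)}$. Call a map $\mathsf R\to\tau_{\le d}Q$ *correct* if it induces $\theta$ on homotopy groups.

**Lemma 4.2.** *For even $d>0$, every correct $\mathbb E_n$-map $\mathsf R\to\tau_{\le d-2}Q$ lifts to a correct $\mathbb E_n$-map $\mathsf R\to\tau_{\le d}Q$.*

*Proof.* Since $\mathsf R$ is a retract of $\mathsf M=MU_{(p)}^{\wedge(p-1)}$, it suffices to prove the corresponding statement for $\mathsf M$.

Choose an $\mathbb E_2$-orientation of $\mathbf B$. It gives a Thom equivalence $\mathbf B\wedge\mathsf M\simeq\mathbf B\wedge BU^{p-1}_+$ of $\mathbb E_n$-$\mathbf B$-algebras. So for $A=\mathbf B$ or $Q$, the $\mathbb E_n$-maps $\mathsf M\to\tau_{\le d}A$ correspond to pointed maps
$$Y:=(B^nBU)^{p-1}\longrightarrow W_d(A):=B^nSL_1(\tau_{\le d}A).$$

The space $B^nBU$ is $SU$ or $BSU$. Using Miller's splitting in the first case, $\Sigma^\infty Y$ is a retract of a sum of spectra, each with cells of a single parity. The infinite loop spaces $W_d(\mathbf B)$ have homotopy only in the parity of $n$. On summands of that parity the obstruction groups vanish, and on the other summands all maps are null. So every map $Y\to W_{d-2}(\mathbf B)$ lifts to $W_d(\mathbf B)$.

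Lifts through one Postnikov stage are permuted transitively by $H^{d+n}(Y;\pi_dA)$. This group for $\mathbf B$ surjects onto the group for $Q$. By induction, $[Y,W_d(\mathbf B)]\to[Y,W_d(Q)]$ is surjective for every $d$. Hence every map $Y\to W_{d-2}(Q)$ lifts to $W_d(Q)$.

It remains to make the lift correct. Since $\pi_*Q$ is torsion-free, correctness means that the $p-1$ underlying complex orientations are the prescribed ones. They already agree over $\tau_{\le d-2}Q$, so they differ by classes in $H^d(\mathbb{CP}^\infty;\pi_dQ)$. Changing the lift by a class in $H^{d+n}(Y;\pi_dQ)$ changes these differences by its restrictions to the $p-1$ copies of $\Sigma^n\mathbb{CP}^\infty$. These restrictions are jointly surjective. ∎

**Proposition 4.3.** *There are an $\mathbb E_n$-ring $R$ with $C$-action, with underlying ring $\mathsf R$, and an equivariant $\mathbb E_n$-map $R\to Q$ inducing $\theta$.*

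*Proof.* We build the Postnikov tower, in the spirit of [BM], starting from $H\mathbb Z_{(p)}\to H\pi_0Q$. Suppose that $X=\tau_{\le d-2}\mathsf R$ has a $C$-action and a correct equivariant map to $\tau_{\le d-2}Q$.

Let $\mathcal D(A)$ be the $\mathbb E_n$-André–Quillen cohomology spectrum of $X$ with coefficients in a $\mathbb Z_{(p)}[C]$-module $A$. Equivariant extensions of $X$ by $\Sigma^dHA$ are classified by $\pi_{-d-1}\mathcal D(A)^{hC}$. The cotangent complex of $X$, base changed to $\mathbb Z_{(p)}$, has finite type. So for torsion-free $A$,
$$\pi_*\mathcal D(A)=\pi_*\mathcal D(\mathbb Z_{(p)})\otimes A.\tag{4.2}$$

Put $M=\pi_dQ/R_d$. By (4.2), all homotopy groups of $\mathcal D(M)$ are acyclic. Hence $\pi_*\mathcal D(M)^{hC}$ injects into $\pi_*\mathcal D(M)$.

Pulling $\tau_{\le d}Q$ back to $X$ gives a class $\kappa\in\pi_{-d-1}\mathcal D(\pi_dQ)^{hC}$. By Lemma 4.2, its underlying class is the image of the $k$-invariant $\kappa_{\mathsf R}$ of $\mathsf R$. So $\kappa$ maps to zero in $\pi_*\mathcal D(M)$, and therefore also in $\pi_*\mathcal D(M)^{hC}$. Thus $\kappa$ lifts to some $\kappa'\in\pi_{-d-1}\mathcal D(R_d)^{hC}$.

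The class $\kappa'$ defines an equivariant extension $X'\to X$ with a map $X'\to\tau_{\le d}Q$. Since $M$ is flat, (4.2) shows that $\pi_*\mathcal D(R_d)\to\pi_*\mathcal D(\pi_dQ)$ is injective. So the underlying class of $\kappa'$ is $\kappa_{\mathsf R}$, and $X'\simeq\tau_{\le d}\mathsf R$ over $X$. Let $R$ be the limit of the tower. ∎

By Proposition 4.1(3), **the map $R\to Q$ is an isomorphism on Tate spectral sequences.**

**Lemma 4.4.** *There is an equivariant map $\nu:\mathsf R^{\wedge p}\to R$ inducing $a_0\otimes\dots\otimes a_{p-1}\mapsto\prod\gamma^ia_i$.*

*Proof.* The orientations $\gamma^io$, for $0\le i\le p-2$, give a ring map $\mathsf R\to\mathbf B$. We must lift the composite $\mathsf R^{\wedge p}\to\mathbf B^{\wedge p}\to\mathbf B\to Q$ to $R$.

The source has even cells and finite type. The cofiber $Q/R$ has even, torsion-free, acyclic homotopy groups. So the homotopy groups of $F(\mathsf R^{\wedge p},Q/R)$ have complete filtrations with acyclic quotients, and are themselves acyclic. An equivariant map $\mathsf R^{\wedge p}\to Q/R$ is therefore null as soon as its underlying map is null. This can be checked rationally, where it is clear. ∎

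## 5. Permanent cycles and survival

For a filtered $\mathbb E_\infty$-ring $F_\bullet$ with $C$-action, define
$$\varphi:F_t\to(F_t^{\wedge p})^{tC}\xrightarrow{\ \nu\ }F_{pt}^{tC}.$$
This map is natural and multiplicative. There is a natural homotopy $\varphi\gamma\simeq\varphi$, because $\gamma$ acts trivially on Tate constructions.

Take $F_\bullet=\tau_{\ge\bullet}B$ and $y\in\pi_{2m}B$. Then $\varphi(y)$ is detected by $(-x^{p-1})^mNy$, since $-x^{p-1}$ is the Euler class of the reduced complex regular representation. For any evenly graded $C$-ring, we also denote this Tate cohomology class by $\varphi(y)$. Define
$$f_j=\varphi(t_j)\in\mathcal H(R_*).$$

The next lemma follows the use of norms to force differentials in [HHR1].

**Lemma 5.1.** *In the Tate spectral sequence of $R$, the class $f_j$ is a permanent cycle that is eventually a boundary.*

*Proof.* The ring map $\varphi:\mathbf B\to\mathbf B^{tC}$ identifies the orientations $o$ and $\gamma o$. So it kills the coefficients $t_j$, $j\ge1$, of the isomorphism between them. Thus $f_j$ lifts to a class in $\pi_*T_{pq_j}(\mathbf B)$ that vanishes in $\pi_*T_0(\mathbf B)$. Now map to $Q$. ∎

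**Lemma 5.2.** *For $B=B\langle k\rangle$, the unit of $T_0(B)$ extends over the Moore spectrum $S/p$. The extension can be chosen so that its composite to $(H\pi_0B)^{tC}$ factors through $H\mathbb Z_{(p)}^{tC}$.*

*Proof.* Put $y=y_k$ and $q=q_k$. Since $\mathrm{Tr}\,y=0$, the translates of $y$ define a map to $\tau_{\ge q}B$ from the cofiber of the diagonal $S^q\to\bigvee_pS^q$. The nullhomotopy used here is unique, since $\pi_{q+1}B=0$.

After applying $\varphi$, the homotopies $\varphi\gamma^i\simeq\varphi$ let us push out along the fold map. This extends $\varphi(y)$ to a map $S^q/p\to T_{pq}(B)$.

The construction is natural for the maps of filtered rings
$$\tau_{\ge\bullet}B\longrightarrow\{\Sigma^tH\pi_tB\}_t\longleftarrow\{\Sigma^tH\mathbb Z_{(p)}[\bar\rho y]_t\}_t,$$
where the last two have zero transition maps. So on the associated graded, the extension factors through $(\Sigma^{pq}H\mathrm{Sym}^p\bar\rho)^{tC}$. By Lemma 2.1, this is the free $H\mathbb Z_{(p)}^{tC}$-module on $\varphi(y)$. Finally, $y$ is a unit, so we may divide by $\varphi(y)$. ∎

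The next argument is a Kudo transgression for total differentials. It is a $p$th-power counterpart of the total Leibniz rule argument in [Wu, §5.6].

**Proposition 5.3.** *The class $b^{p^{j-1}}$ lifts to $\pi_*(\tau_{<q_j}R)^{tC}$.*

*Proof.* Tate constructions commute with ultraproducts of spectra whose homotopy lies in a fixed finite range. So it suffices to lift $b^{p^{j-1}}$ to $T_0/T_{q_j}$, where $T=T_\bullet(B\langle k\rangle)$ and $k$ is arbitrary. All weights are multiples of $q_1$, which settles the case $j=1$.

Let $u\in\pi_{2m}(T_0/T_q)$ be a lift, with $m=p^{j-1}$ and $q=q_j$. It corresponds to a filtered map $M\to T$, where $M_t=S^{2m-1}$ for $0<t\le q$ and $M_t=0$ otherwise. The associated graded of $M$ has one cell $u$, of dimension $2m$ in weight $0$, and one cell $v$, of dimension $2m-1$ in weight $q$.

The $\mathbb E_\infty$-structure and Lemma 5.2 give a filtered map
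$$D_pM\wedge S/p\to T\wedge S/p\to T,$$
where $D_i$ denotes the $i$th extended power. We have $D_iS^{2m-1}=0$ for $1<i<p$. So $D_pM$ has just three graded pieces:

- $D_pS^{2m}$ in weight $0$;
- $S^{2mp-1}$ in weight $q$;
- $D_pS^{2m-1}$ in weight $pq$.

The boundary of $u^p$ in the middle piece is $p\,u^{p-1}v$, which vanishes after smashing with $S/p$. Hence $b^{p^j}$ lifts to $T_0/T_{pq}$. The boundary of this lift in $\mathrm{gr}_{pq}T$ comes from $D_pS^{2m-1}\wedge S/p$.

The image of $v$ in $\hat H^{\rm odd}(C;B_q)$ is represented by a traceless element, so it comes from a module map $\bar\rho\to B_q$. The graded $\mathbb E_\infty$-ring $\mathrm{gr}\,T$ is functorial in the graded $C$-ring $B_*$. By Lemma 5.2, $S/p$ acts on it through $H\mathbb Z_{(p)}^{tC}$. So our boundary lies in the image of $\hat H^{\rm odd}(C;\mathrm{Sym}^p\bar\rho)=0$.

The lift therefore extends to $T_0/T_{pq+q_1}$, and $pq_j+q_1=q_{j+1}$. ∎

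Choose such a lift, and define $h_j\in\hat H^{\rm odd}(C;R_{q_j})$ to be its boundary. This class is a permanent cycle, and it represents $d_{q_j+1}(b^{p^{j-1}})$.

## 6. The class $h_j$ is indecomposable

Put $H=H\mathbb F_p$, and write $H\mathbb Z$ for $H\mathbb Z_{(p)}$. Let $\mathcal P$ be the total Milnor reduced power. It is multiplicative, and on the generator $w\in H^2(\mathbb{CP}^\infty)$ it is given by
$$\mathcal P(w)=\sum_{i\ge0}g_iw^{p^i},\qquad g_0=1.$$
By an *operation* we mean the coefficient in $\mathcal P$ of a nonconstant monomial in the indeterminates $g_i$. The coefficient $\partial_i$ of $g_i$ is a derivation of degree $q_i$.

Operations act on $H\wedge X$ through the first factor. They induce maps of Tate spectral sequences that lower weight by their degree. We apply them to integral classes after reduction modulo $p$.

Let $e$ be the orientation of $BP$. In $(H\wedge BP)^*(\mathbb{CP}^\infty)$ we have $w=\sum m_le^{p^l}$ and $\mathcal Pe=e$. Hence
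$$\mathcal P(m_l)=\sum_ig_im_{l-i}^{p^i}.\tag{6.1}$$

**Lemma 6.1.** *No nonzero class of positive weight in $\mathcal H(K)$ is killed by all operations. The Tate spectral sequences of $H\mathbb Z\wedge R$ and $H\wedge R$ collapse.*

*Proof.* We have
$$\mathcal H(K)=\mathbb F_p[x^{\pm1},Nm_1,Nm_2,\dots]\otimes\Lambda([m_1],[m_2],\dots).$$
Also $\mathcal H(K/p)=\mathcal H(K)\otimes\Lambda(\iota)$, where $\iota$ generates $\hat H^{-1}(C;\mathbb F_p)$.

The element $\partial_l(Nm_i)$ is a trace. Moreover $\partial_l[m_i]=0$ for $i<l$, and $\partial_l[m_l]=\iota$. Suppose that $c$ is killed by all operations. If some $[m_l]$ occurs in $c$, take the largest such $l$; then $\partial_lc\ne0$, a contradiction. So $c$ is a polynomial in $x^{\pm1}$ and the $Nm_i$.

The map $K/p\to\mathbb F_p[m_1,m_2,\dots]$, $\gamma^am_i\mapsto m_i$, commutes with operations and sends $Nm_i$ to $m_i^p$. By (6.1), its target is the regular comodule of the algebra of reduced powers, whose only primitives are constants. Hence $c=0$ if its weight is positive.

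Now suppose $d_r$ is the first nonzero differential for $H\mathbb Z\wedge R$. Through this page, the spectral sequence for $H\wedge R$ is obtained by adjoining the permanent cycle $\iota$. Choose $c$ of least weight with $d_rc\ne0$. Operations lower weight, so they all kill $d_rc$. This contradicts the first statement. ∎

**Lemma 6.2.** *For $l\ge0$ there is a class $z_l\in\pi_{2p^l}(H\mathbb Z\wedge R)^{tC}$ with these properties.*

1. *Its weight zero term is $b^{p^l}$.*
2. *An operation of degree $d$ sends it into filtration at least $q_{l+1}-d$.*
3. *The class $\partial_{l+1}z_l$ has nonzero weight zero term.*

*Proof.* Put $A=BP^{\wedge p}$, with the permutation action. Lemma 4.4 gives a unital equivariant map $A\to R$, so we may work with $A$.

Let $\zeta_l$ be the image of $m_l$ under
$$H\mathbb Z\wedge BP\to H\mathbb Z\wedge A^{tC}\to(H\mathbb Z\wedge A)^{tC},$$
and put $z_l=\zeta_l/x$. From now on work modulo $p$. Then $w=\sum\zeta_le^{p^l}$, and the $\zeta_l$ satisfy (6.1).

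There is a second ring map $\varphi:H\wedge BP\to(H\wedge A)^{tC}$, given by the Tate diagonal of $H\wedge BP$ and the multiplication of $H$. It agrees with the first map on $BP$, but it sends $w$ to $w-x^{1-p}w^p$. Applying it to $w=\sum m_le^{p^l}$ gives
$$\zeta_l-x^{1-p}\zeta_{l-1}^p=\varphi(m_l).$$
So $z_l-z_{l-1}^p$ has filtration at least $pq_l$. Since $z_0=b$, this proves (1).

By telescoping, $z_l-z_{l-i}^{p^i}$ has filtration at least
$$2(p^{l+1}-p^i)=q_{l+1}-q_i.$$
This also holds trivially for $i>l$, if we put $z_{l-i}=0$. Finally,
$$\mathcal P(z_l)-z_l=\frac{\sum_{i\ge1}g_ix^{p^i}\big(z_{l-i}^{p^i}-z_l\big)}{\sum_{i\ge0}g_ix^{p^i}}.$$
This proves (2). It also gives $\partial_{l+1}z_l=-x^{p^{l+1}-1}z_l$, which proves (3). ∎

**Proposition 6.3.** *The class $h_j$ has nonzero image in the Tate cohomology of the indecomposables $\bar\rho t_j$.*

*Proof.* Put $q=q_j$, and let $R_q^{\rm dec}\subset R_q$ be the decomposables. Let $X$ be the cofiber of $\Sigma^qHR_q^{\rm dec}\to\tau_{\le q}R$. Its integral homology is $K_t$ in degrees $t<q$, and $K_q/R_q^{\rm dec}$ in degree $q$.

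If the proposition fails, then $b^{p^{j-1}}$ lifts to $\pi_*X^{tC}$. Let $z\in\pi_*(H\mathbb Z\wedge X)^{tC}$ be the Hurewicz image of a lift. It is killed by all operations. The difference $z_{j-1}-z$ has positive filtration.

Suppose this difference lifts to filtration $t$, where $0<t<q$, with leading term $c\in\mathcal H(K_t)$. By Lemma 6.2(2), every operation sends $c$ to a boundary. In weights below $q$, the boundaries are those of $H\wedge R$, which vanish by Lemma 6.1. The same lemma then gives $c=0$.

So the difference lifts to filtration $q$, with leading term in $\hat H^{\rm even}(C;K_q/R_q^{\rm dec})$. The map $\partial_j:K_q\to\mathbb F_p$ kills decomposables, so it factors through $\bar\rho m_j$. That module has no even Tate cohomology. Hence $\partial_j(z_{j-1}-z)=\partial_jz_{j-1}$ has zero weight zero term. This contradicts Lemma 6.2(3). ∎

## 7. Proof of Theorem A

Proposition 4.3 and Theorem 2.3 give $R$ and part (1). Lemma 2.1 and Proposition 6.3 show that $b^{\pm1}$, the $h_j$ and the $f_j$ freely generate the $E_2$-page. The $h_j$ and $f_j$ are permanent cycles by §5.

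Suppose inductively that the differentials (1.1) of index less than $j$ are the only ones so far. The page is then
$$\mathbb F_p[b^{\pm p^{j-1}}]\otimes\Lambda(h_j,h_{j+1},\dots)\otimes\mathbb F_p[f_j,f_{j+1},\dots].$$
By Proposition 5.3, the next differential is $d_{q_j+1}(b^{p^{j-1}})=h_j$. Put $\epsilon_j=b^{(p-1)p^{j-1}}h_j$. The following page is
$$\mathbb F_p[b^{\pm p^{j}}]\otimes\Lambda(\epsilon_j,h_{j+1},\dots)\otimes\mathbb F_p[f_j,f_{j+1},\dots].$$

By Lemma 5.1, $f_j$ must be hit. The source has stem $q_j+1$ and weight less than $pq_j$. Since $q_{j+1}>pq_j$, the only such class is $\epsilon_j$, up to a scalar. This gives the second differential of (1.1). Its length is less than $q_{j+1}+1$, so $b^{p^j}$ supports no differential in the meantime. This completes the induction and proves (2).

The $E_\infty$-page is $\mathbb F_p\{1\}$. The filtration $T_\bullet(R)$ is complete [NS, Lemma I.2.6], it is constant in weights $\le0$, and its $E_2$-page is finite in each bidegree. So the spectral sequence converges strongly, and $R^{tC}\simeq H\mathbb F_p$.

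Finally, the cofree functor to genuine $C$-spectra is lax symmetric monoidal, and the geometric fixed points of $F(EC_+,R)$ are $R^{tC}$. ∎

## 8. Proof of Theorem C

Up to a power of $b$, the class $h_j$ is represented by a traceless element. By Proposition 6.3, we may therefore choose the $y_j$ anew so that $h_j$ is a unit times $[y_j]$.

Apply §3 to these generators and extend scalars to $\overline{\mathbb F}_p$. We obtain an equivariant ring map $\theta:R_*\to E_*$ that kills $h_j$ for $j>k$. By §3, $E_*$ is a completed localization of the symmetric algebra on the $k$ copies of $\bar\rho$ generated by the $y_j(Nu)^{-p^{j-1}}$. Lemma 2.1 then gives the stated $E_2$-page, with $\delta=\varphi(u)$.

We transfer the differentials along the equivariant ring maps
$$E\longrightarrow L:=L_{K(\ell)}(E\wedge R)\longleftarrow R,\qquad \ell=k(p-1).$$

**Lemma 8.1.** *Let $S\to S'$ be an equivariant finite étale map of evenly graded $C$-rings. Then $\mathcal H(S')$ is a direct factor of $\mathcal H(S)\otimes_{\varphi,S}S'$, cut out by an idempotent in the image of $S'$. The map sends $a\otimes s$ to $a\,\varphi(s)$.*

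*Proof.* Let $V$ be a finite projective $S$-module. The map
$$\mathcal H(S)\otimes_{\varphi,S}V\to\mathcal H\Big(\bigotimes\nolimits_i(\gamma^i)^*V\Big)$$
is an isomorphism, where the tensor product on the right is over $S$. Indeed, both sides are additive in $V$, and they agree when $V$ is free of rank one.

Apply this to $V=S'$, and put $A=\bigotimes_i(\gamma^i)^*S'$. Multiplication $A\to S'$ is a surjection of finite étale $S$-algebras. So it is the projection defined by an invariant idempotent $e$. We have $e=\varphi(e)$ in $\mathcal H(A)$. This lies in the image of $S'$, because the translates of $S'$ generate $A$. ∎

Put $I=(p,v_1,\dots,v_{\ell-1})$ and $J=(f_1,\dots,f_{k-1})$.

**Lemma 8.2.** *We have*
$$\mathcal H(L_*)=\big(\mathbb F_p[b^{\pm1}]\otimes\Lambda(h_1,h_2,\dots)\otimes P\big)^\wedge_J.$$
*Here $P$ is a $J$-complete ring in which $\varphi(E_*R)$ is dense, $f_1,\dots,f_{k-1}$ is a regular sequence, and $f_k$ is a unit.*

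*Proof.* Let $S$ be the $I$-adic completion of $R_*[(Nv_\ell)^{-1}]$. Lubin–Tate space is a profinite Galois cover of the formal neighbourhood of the height $\ell$ locus in the moduli of formal groups. Hence $L_*=(E_*R)^\wedge_I$ is the completion of a union $S'$ of $C$-stable finite étale $S$-algebras.

Put $P_0=\mathbb F_p[f_1,f_2,\dots][\varphi(v_\ell)^{-1}]$. The first paragraph of the proof of Lemma 2.2 shows that at a fixed point of $R_*/p$ the height is $i(p-1)$, where $t_i$ is the first nonzero coefficient with $i\ge1$. So $\varphi(I)$ and $J$ have the same radical in $P_0$, and $f_k$ is a unit modulo $J$.

Both $I$-adic completions above are derived completions along the regular sequence of invariants $p,Nv_1,\dots,Nv_{\ell-1}$. They therefore commute with the periodic complex that computes Tate cohomology. When $J$ acts regularly on that cohomology, the effect on $\mathcal H$ is ordinary $J$-adic completion. This first gives
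$$\mathcal H(S)=\big(\mathbb F_p[b^{\pm1}]\otimes\Lambda(h_1,h_2,\dots)\otimes P_0\big)^\wedge_J.$$

By Lemma 8.1, $\mathcal H(S')$ is obtained from this by a flat extension of $(P_0)^\wedge_J$, generated by $\varphi(S')$. So $J$ still acts regularly. Completing once more proves the lemma. ∎

The norm map of $E$ and Lemma 4.4 give an equivariant map $(E\wedge R)^{\wedge p}\to E\wedge R$. Hence $\varphi(E_*R)$ consists of permanent cycles.

Theorem A now determines the spectral sequence of $L$ page by page. The differentials are linear over $\mathbb F_p[f_1,\dots,f_{k-1}]$, hence continuous. On a dense subring they are given by (1.1). Each resulting complex is a completed sum of two-term complexes whose maps are $0$, a unit, or the non-zero-divisor $f_j$ on $P/(f_1,\dots,f_{j-1})$. So every page is the $J$-completed base change of the corresponding page for $R$.

The same formulas define an abstract spectral sequence $\mathcal M$ with $E_2$-page $\mathcal H(E_*)$, namely the one asserted in Theorem C.

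The identity of $E_*$ and the map $\theta$ extend to an equivariant ring map $\varepsilon:L_*\to E_*$, which classifies the identity isomorphism of the formal group. On Tate cohomology, $\varepsilon$ commutes with $\varphi$, preserves $b$ and $h_1,\dots,h_k$, and kills the other $h_j$. So it defines a map from the spectral sequence of $L$ to $\mathcal M$. The composite
$$E_r(E)\to E_r(L)\to\mathcal M_r$$
is the identity for $r=2$. It is therefore an isomorphism of spectral sequences, which proves the statement about differentials.

It remains to find the period. A unit of $\pi_dE^{hC}$ gives a permanent cycle that is a unit in $\hat H^0(C;E_d)$. Modulo products of the $h_j$, it has the form $b^ea$, where $a$ is a unit series in $\delta^{\pm1}$ and the $f_i$. If $a$ has stem $2m$, then $d=2pm$ and $e=(p-1)m$.

Suppose $p^{j-1}\mid e$, with $j\le k$. The part of $d_{q_j+1}$ of this class that is linear in the exterior generators is
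$$(e/p^{j-1})\,b^{e-p^{j-1}}a\,h_j.$$
It must vanish, so $p^j\mid e$. By induction $p^k\mid m$, and hence $2p^{k+1}\mid d$.

Conversely, $(Nu)^{p^k}=\pm\,\delta^{p^k}b^{(p-1)p^k}$ is a permanent cycle of the Tate spectral sequence. The homotopy fixed point and Tate spectral sequences have the same $E_r$-term in cohomological degree $r$. So this class also survives in the homotopy fixed point spectral sequence. It gives a unit of degree $2p^{k+1}$. ∎
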